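\documentclass[12pt,a4paper]{amsart}

\usepackage[british]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Leb}{\mathcal{L}^1}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\iiv}{\overline{\imath}}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}

\begin{document}

\title[Self-similar sets without interior]{On self-similar sets of positive measure and empty interior on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics subject classification: 28A80, 37C45, 60K35.\\
\indent Keywords: Self-similar sets, Interior points, Absolute continuity, Self-affine functions, Level sets.}

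\begin{abstract}
We construct self-similar subsets of the real line which have positive Lebesgue measure and contain no interval. This answers a question of Peres and Solomyak. We give an explicit example, and we show that two contraction ratios are enough. We also construct self-similar measures with $L^r$ densities and nowhere dense supports. As an application, we find a self-affine function of Okamoto type whose Lebesgue typical level sets have the expected positive dimension, although a dense set of its level sets is finite.
\end{abstract}

\maketitle

\section{Introduction}

Consider a self-similar iterated function system (IFS) on the real line,
\[
  \mathcal{S}=\{S_i(x)=r_ix+t_i\}_{i=1}^M,\qquad 0<|r_i|<1.
\]
Hutchinson \cite{Hut} showed that exactly one non-empty compact set $\Lambda$ satisfies $\Lambda=\bigcup_i S_i(\Lambda)$. It is called the attractor of $\mathcal S$, or a self-similar set. Such a set can be large in three ways: it can have dimension one, positive Lebesgue measure, or non-empty interior. Peres and Solomyak \cite{PS} asked in 2000 whether the last two properties are the same:
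\begin{quote}
\emph{Must a self-similar set $\Lambda\subset\mathbb{R}$ of positive Lebesgue measure contain an interval?}
\end{quote}

The answer is yes if $\sum_i|r_i|=1$, by a theorem of Schief \cite{Sch}. It is also yes under the weak separation property, by Zerner \cite{Zer}. Cs\"ornyei, Jordan, Pollicott, Preiss and Solomyak \cite{CJPPS} found counterexamples to the analogous statement in the plane, but their construction needs two dimensions.

On the line, further progress has concerned random models. Dekking, Simon, Sz\'ekely and Szekeres \cite{DSSS}, who record the deterministic problem as open, proved the existence of interior points for randomly perturbed systems; see also B\'ar\'any and Rams \cite{BR}. Orgov\'anyi and Simon \cite{OS} showed that deleting cylinders at random can produce sets of positive measure without interior. The dimension of self-similar measures on the line is now understood, by the work of Hochman \cite{Hoc} and the recent proofs of the exact overlaps conjecture \cite{OAI,KK1}. These results do not address the question above.

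The same problem appears in the study of level sets of self-affine functions. Okamoto's function \cite{Oka} depends on a parameter $a$, and its graph projects to the ${\sf y}$-axis as an overlapping self-similar system. Prokaj and B\'ar\'any \cite{PB} proved that for typical $a\in(1/2,1)$, Lebesgue almost every level set has dimension one less than the graph. Their proof finds self-similar sets of positive measure in the range, and then applies the Lebesgue density theorem. It is natural to ask whether self-similarity forces such measure-theoretic statements to hold on an open set as well.

\subsection{New results}

We show that the answer to the question of Peres and Solomyak is no. For a finite set $\B$ of integers greater than one, let $\Lambda_{\B}$ be the attractor of
\begin{equation}\label{eq:ifs}
  \mathcal{S}_{\B}=\left\{S_{b,d}(x)=\frac{x+d}{b}\ :\ b\in\B,\ 1\leq d\leq b-1\right\}.
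\end{equation}
Thus $\Lambda_\B$ consists of the numbers which have an expansion without the digit $0$, when the base may be chosen from $\B$ anew for every digit. We write $\Leb$ for the Lebesgue measure.

\begin{theorem}[Main Theorem 1]\label{thm:1}
Let $\B=\{210,420,630,1050\}$. Then the self-similar set $\Lambda_\B\subset[0,1]$ has empty interior, and
\[
  \Leb(\Lambda_\B)>\frac34 .
\]
\end{theorem}

Two contraction ratios suffice, provided that they are multiplicatively independent.

\begin{theorem}[Main Theorem 2]\label{thm:2}
Let $p,q\geq2$ be distinct integers, and write $\Lambda_N=\Lambda_{\{p^N,q^N\}}$. Then $\Lambda_N$ has empty interior for every $N\geq1$. Moreover,
\begin{enumerate}
  \item[{\bf (1)}] if $\log p/\log q\in\mathbb{Q}$, then $\Leb(\Lambda_N)=0$ for every $N$;
  \item[{\bf (2)}] if $\log p/\log q\notin\mathbb{Q}$, then $\lim_{N\to\infty}\Leb(\Lambda_N)=1$.
\end{enumerate}
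\end{theorem}

The similarity dimension of these systems, that is, the solution of $\sum_i|r_i|^s=1$, tends to $1$ as $N\to\infty$. Hence Schief's theorem does not extend to similarity dimensions below $1+\varepsilon$ for any $\varepsilon>0$.

Even absolute continuity of a self-similar measure, with any prescribed finite order of integrability, does not produce an interval.

\begin{theorem}[Main Theorem 3]\label{thm:3}
For every $r\in[2,\infty)$ there exists a self-similar measure on $\mathbb{R}$ which has a density in $L^r$ and whose support is nowhere dense.
\end{theorem}

We now return to level sets. Let $y_0=0,y_1,\dots,y_M=1$ be points of $[0,1]$ with $0<|y_j-y_{j-1}|<1$, and put $S_j(y)=y_{j-1}+(y_j-y_{j-1})y$. There is a unique continuous $F\colon[0,1]\to[0,1]$ with
\begin{equation}\label{eq:F}
  F\left(\frac{x+j-1}{M}\right)=S_j(F(x))\qquad(x\in[0,1],\ 1\leq j\leq M),
\end{equation}
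see \cite{Bar}. We call $F$ a function of \emph{Okamoto type}. Okamoto's function corresponds to the points $0,a,1-a,1$. We denote the level sets by $L_y=F^{-1}(y)$.

\begin{theorem}[Main Theorem 4]\label{thm:4}
Let $s_0=1+\frac{\log9}{\log4830}$. There exists a function $F$ of Okamoto type with the following properties.
\begin{enumerate}
  \item[{\bf (1)}] The graph of $F$ has Hausdorff and box dimension $s_0$, and the occupation measure $F_*\Leb$ has a density in $L^2$.
  \item[{\bf (2)}] $\dim_{\rm H}L_y=s_0-1$ for $\Leb$-almost every $y\in[0,1]$.
  \item[{\bf (3)}] $L_y$ is finite for a dense set of $y\in[0,1]$, and $\dim_{\rm H}L_y=0$ for a residual set of $y\in[0,1]$.
\end{enumerate}
\end{theorem}

All four theorems come from one observation. A choice of bases is an oriented path in the lattice formed by the products $B$ of elements of $\B$. A number $y$ belongs to $\Lambda_\B$ if along some infinite path the numbers $By \bmod 1$ avoid a short interval to the right of $0$. This is an oriented percolation problem. For a typical $y$, the numbers $By\bmod 1$ are independent enough for percolation to occur. Near suitable rational numbers, however, they become small simultaneously and cut every path.

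The tools which exploit this observation have well-known sources. Our measures are averages of Riesz-type products, and we estimate them by a version of the second moment method for oriented percolation and directed polymers \cite{CD,IS,Bol}. For two bases we use the multiscale decomposition of a sparse set due to G\'acs \cite{Gac}; see also \cite{DRS}.

Our systems have exact overlaps and more than one contraction ratio. We do not know whether either feature can be avoided.

\section{Preliminaries}

\subsection{Iterated function systems and dimension}

Let $\{S_i\}_{i=1}^M$ be a self-similar IFS, and let $(p_i)_{i=1}^M$ be a probability vector. The corresponding \texttt{self-similar measure} is the unique Borel probability measure fixed by the operator
\begin{equation}\label{eq:hutch}
  \nu\mapsto\sum_{i=1}^Mp_i\,(S_i)_*\nu .
\end{equation}
It is the weak limit of the iterates of any compactly supported probability measure. Its support is the attractor of the maps with $p_i>0$, see \cite{Hut}. For a finite word $\iiv=(i_1,\dots,i_n)$ we write $S_{\iiv}=S_{i_1}\circ\cdots\circ S_{i_n}$.

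We use two standard facts on Hausdorff dimension, see \cite{BP}. The first is Billingsley's lemma. Let $\nu$ be a Borel probability measure on $E\subset[0,1]$, and let $I_n(x)$ be the $M$-adic interval of length $M^{-n}$ containing $x$. If
\[
  \liminf_{n\to\infty}\frac{\log\nu(I_n(x))}{-n\log M}\geq s\quad\text{for $\nu$-almost every $x$},
\]
then $\dim_{\rm H}E\geq s$. The second is Marstrand's slicing inequality. If the horizontal slices of a planar set have Hausdorff dimension at least $s>0$ for a set of heights of positive Lebesgue measure, then the set has Hausdorff dimension at least $1+s$.

\subsection{Tools from harmonic analysis}

We identify functions on $\T=\mathbb{R}/\Z$ with $1$-periodic functions. We write $\{x\}$ for the fractional part of $x$, and $v_p(k)$ for the exponent of the prime $p$ in the integer $k$. In this subsection, $m$ is a product of four distinct primes.

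\begin{definition}
A function $f\in L^1(\T)$ is \texttt{primitive} if $\widehat f(k)=0$ whenever $\gcd(k,m)>1$. In particular, a primitive function has integral zero.
\end{definition}

The martingale argument in the next lemma goes back to Gundy and Varopoulos \cite{GV}.

\begin{lemma}\label{lem:orth}
For every $r\in[2,\infty)$ there is a constant $C_r\geq1$, independent of $m$ and with $C_2=1$, such that the following holds. Let $B$ range over a finite set of positive integers whose prime factors divide $m$, and let the functions $f_B\in L^r(\T)$ be primitive. Then the functions $f_B(Bx)$ are pairwise orthogonal, and for every $c\in\mathbb{R}$
\[
  \Big\|c+\sum_Bf_B(Bx)\Big\|_r^2\leq C_r\Big(c^2+\sum_B\|f_B\|_r^2\Big).
\]
\end{lemma}

\begin{proof}
The Fourier coefficients of $f_B(Bx)$ are supported on the non-zero integers $k$ with $v_p(k)=v_p(B)$ for every prime $p\mid m$. These sets are disjoint for different $B$. This proves the orthogonality and the case $r=2$.

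Fix a prime $p$. The conditional expectation with respect to the $p^{-v}$-periodic sets keeps exactly the frequencies divisible by $p^v$. Suppose that $h_v$ only has frequencies $k$ with $v_p(k)=v$. Then the $h_v$, taken in decreasing order of $v$, are martingale differences. Burkholder's square function inequality \cite{Bur} and Minkowski's inequality give
\[
  \Big\|\sum_vh_v\Big\|_r^2\leq A_r\Big\|\sum_v|h_v|^2\Big\|_{r/2}\leq A_r\sum_v\|h_v\|_r^2,
\]
where $A_r\geq1$ depends only on $r$. Applying this successively for the four prime factors of $m$, we obtain the claim with $C_r=2A_r^4$.
\end{proof}

\section{Proving that the interior is empty}

If $y\in\Lambda_\B$, then there are $b_1,b_2,\ldots\in\B$ such that the products $B_0=1$ and $B_n=b_1\cdots b_n$ satisfy
\begin{equation}\label{eq:path}
  B_ny\in\Z+\left[\frac{1}{b_{n+1}},1\right]\qquad\text{for every }n\geq0 .
\end{equation}
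Indeed, $y=S_{b_1,d_1}\circ\cdots\circ S_{b_n,d_n}(x)$ with $x\in S_{b_{n+1},d_{n+1}}[0,1]$ and $d_{n+1}\geq1$, and then $B_ny-x\in\Z$. We write $b^*=\max\B$.

\begin{proposition}\label{prop:empty}
Suppose that the elements of $\B$ have a common divisor greater than one, or that $\B$ has two elements. Then $\Lambda_\B$ is nowhere dense.
\end{proposition}

\begin{proof}
Since $\Lambda_\B$ is closed, it is enough to show that its complement is dense.

First, let $m>1$ divide every element of $\B$. Take $k\in\Z$, $n\geq1$ and
\[
  y=\frac{k}{m^n}+\varepsilon,\qquad0<\varepsilon<(b^*)^{-n-1}.
\]
For every choice of bases, $m^n$ divides $B_n$. Hence $\{B_ny\}=B_n\varepsilon\in(0,1/b^*)$, and $y\notin\Lambda_\B$ by \eqref{eq:path}. Such points $y$ are dense.

It remains to treat $\B=\{P,Q\}$ with $P>Q$ coprime. Let $i\geq1$ and $j\geq0$, and choose $J\geq0$ such that $Q^{j+J}\equiv1\pmod{P^i}$. Put
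\[
  y=\frac{Q^j}{P^i}+\varepsilon,\qquad0<\varepsilon<P^{-i-1}Q^{-J-1}.
\]
Suppose that \eqref{eq:path} holds, and write $B_n=P^{i_n}Q^{j_n}$. Let $n$ be the first index for which either $i_n=i$, or $j_n=J$ and $b_{n+1}=Q$. This index exists, and it satisfies $i_n\leq i$ and $j_n\leq J$. In particular $B_n\varepsilon<1/(PQ)$.

If $i_n=i$, then $\{B_ny\}=B_n\varepsilon\in(0,1/P)$. If $i_n<i$, then $b_{n+1}=Q$ and
\[
  0<\{B_ny\}=P^{i_n-i}+B_n\varepsilon<\frac1P+\frac1{PQ}\leq\frac1Q .
\]
Both cases contradict \eqref{eq:path}, so $y\notin\Lambda_\B$. As $\log P/\log Q$ is irrational, the numbers $Q^j/P^i$ are dense in $(0,\infty)$. This completes the proof.
\end{proof}

\section{Absolutely continuous measures}\label{sec:ac}

In this section we prove Theorems~\ref{thm:1} and~\ref{thm:3}. Fix a prime $\ell\geq7$, and let
\[
  m=30\ell,\qquad\B=\{m,2m,3m,5m\}.
\]
The system in Theorem~\ref{thm:1} corresponds to $\ell=7$.

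\subsection{Choice of the weights}

For $d\in\Z$ and $x\in\mathbb{R}$ define
\[
  g(d)=\prod_{p\in\{2,3,5,\ell\}}\big(\mathbf{1}_{p\mid d}-\mathbf{1}_{p\mid d+1}\big),
  \qquad G(x)=g(\floor{mx}).
\]
The function $g$ is $m$-periodic, and its values lie in $\{-1,0,1\}$. By the Chinese remainder theorem, it is non-zero on exactly $16$ residues modulo $m$. Each of its four factors changes sign under $d\mapsto-1-d$. Therefore
\begin{equation}\label{eq:sym}
  g(m-1-d)=g(d),\qquad g(0)=g(m-1)=1.
\end{equation}

\begin{lemma}\label{lem:G}
If $h\in L^r(\T)$ is $1/m$-periodic, then $Gh$ is primitive and
\[
  \|Gh\|_r=(16/m)^{1/r}\|h\|_r .
\]
\end{lemma}

\begin{proof}
Let $p$ be a prime factor of $m$. For $0\leq j<p$, the integers $d+jm/p$ run through all residues modulo $p$, and they are constant modulo the other three primes. Hence $\sum_{j=0}^{p-1}G(x+j/p)=0$. Since $h$ is $1/p$-periodic, the same identity holds for $Gh$. It implies that $\widehat{Gh}(k)=0$ whenever $p\mid k$.

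The norm identity holds because $|G|$ is the indicator function of $16$ of the $m$ periods of $h$.
\end{proof}

Let $\mathbf w=(w_b)_{b\in\B}$ be a probability vector, and let $\theta=(\theta_b)_{b\in\B}\in[0,1]^4$. We give the map $S_{b,d}(x)=(x+d)/b$ the weight
\begin{equation}\label{eq:weights}
  \frac{w_b}{b}\big(1-\theta_b\,G(d/b)\big)\qquad(b\in\B,\ 0\leq d\leq b-1).
\end{equation}
The function $G$ has integral zero and is constant on each $[d/b,(d+1)/b)$. So these weights form a probability vector. Let $\mu_{\mathbf w,\theta}$ be the corresponding self-similar measure.

If $\theta_b=1$ for every $b$, then the maps with $d=0$ have weight zero. In that case $\mu_{\mathbf w,\theta}$ is supported on $\Lambda_\B$.

Let $P_t$ be the distribution of the product of $t$ independent elements of $\B$, each chosen according to $\mathbf w$. If $P_t(B)>0$, then $t=v_\ell(B)$, and the bases $2m,3m,5m$ occur $v_2(B)-t$, $v_3(B)-t$ and $v_5(B)-t$ times in the product. Thus the $P_t$ are multinomial distributions with pairwise disjoint supports. Set
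\[
  \Gamma(\mathbf w)=\sum_{t=0}^\infty\sum_BP_t(B)^2 .
\]

\begin{lemma}\label{lem:green}
If $\kappa=4\min_bw_b>0$, then $\Gamma(\mathbf w)\leq3/\kappa$.
\end{lemma}

\begin{proof}
Let $\gamma_t$ be the value of $\max_BP_t(B)$ for the uniform vector $\mathbf w$. This sequence is non-increasing, and it starts with $1,\frac14,\frac18,\frac3{32}$. The bound $\binom{2n}{n}\leq4^n/\sqrt{\pi n}$ gives
\[
  \gamma_{4k}=4^{-4k}\binom{4k}{2k}\binom{2k}{k}^2\leq\frac{1}{\sqrt2\,(\pi k)^{3/2}}\qquad(k\geq1).
\]
Therefore
\[
  \sum_{t=0}^\infty\gamma_t\leq\frac{47}{32}+\frac{4\,\zeta(3/2)}{\sqrt2\,\pi^{3/2}}<3 .
\]

For general $\mathbf w$, each base can be sampled by using the uniform distribution with probability $\kappa$, and another distribution otherwise. Condition on which steps are uniform, and on the outcomes of the other steps. This gives
\[
  \sum_BP_t(B)^2\leq\max_BP_t(B)\leq\sum_{j=0}^t\binom tj\kappa^j(1-\kappa)^{t-j}\gamma_j .
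\]
Now sum over $t$, using $\sum_{t\geq j}\binom tj\kappa^j(1-\kappa)^{t-j}=1/\kappa$.
\end{proof}

\subsection{Bounding the density}

\begin{proposition}\label{prop:ac}
Let $r\in[2,\infty)$, and suppose that
\[
  \eta:=C_r\,(16/m)^{2/r}\,\Gamma(\mathbf w)<1 .
\]
Then $\mu_{\mathbf w,\theta}$ has a density $W$ with $\|W\|_r^2\leq C_r/(1-\eta)$.
\end{proposition}

\begin{proof}
Apply the operator \eqref{eq:hutch} $n$ times to $\Leb|_{[0,1]}$. Let $W_n$ be the resulting density, viewed as a function on $\T$. Then $W_0=1$ and
\[
  W_{n+1}(x)=\sum_{b\in\B}w_b\big(1-\theta_bG(x)\big)W_n(bx).
\]
Put $V_n(x)=\sum_bw_b\theta_bW_n(bx)$. This function is $1/m$-periodic, and $\|V_n\|_r\leq\|W_n\|_r$. The recursion now reads
\[
  W_{n+1}(x)=\sum_{b\in\B}w_bW_n(bx)-(GV_n)(x).
\]
Iterating it, we obtain
\begin{equation}\label{eq:expansion}
  W_n(x)=1-\sum_{t=0}^{n-1}\sum_BP_t(B)\,(GV_{n-1-t})(Bx).
\end{equation}
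Each $B$ occurs in \eqref{eq:expansion} for at most one $t$, and the functions $GV_k$ are primitive by Lemma~\ref{lem:G}. Hence Lemmas~\ref{lem:orth} and~\ref{lem:G} yield
\[
  \|W_n\|_r^2\leq C_r+\eta\max_{k<n}\|W_k\|_r^2 .
\]
By induction, $\|W_n\|_r^2\leq C_r/(1-\eta)$ for every $n$. A subsequence of $(W_n)$ therefore converges weakly in $L^r$ to a function $W$ satisfying the same bound. The measures $W_n\,\mathrm{d}x$ converge weakly to $\mu_{\mathbf w,\theta}$, so $W$ is its density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The interior is empty by Proposition~\ref{prop:empty}. Take $\ell=7$, $r=2$, $w_b=1/4$ and $\theta_b=1$. Lemma~\ref{lem:green} gives $\eta\leq3\cdot16/210=8/35$. So $\Lambda_\B$ carries a probability density $W$ with $\|W\|_2^2\leq35/27$. By the Cauchy--Schwarz inequality,
\[
  \Leb(\Lambda_\B)\geq\|W\|_2^{-2}\geq\frac{27}{35}>\frac34 .\qedhere
\]
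\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Take $w_b=1/4$ and $\theta_b=1$, and choose the prime $\ell$ so large that $3C_r(16/m)^{2/r}<1$. By Proposition~\ref{prop:ac}, the self-similar measure $\mu_{\mathbf w,\theta}$ has a density in $L^r$. Its support lies in $\Lambda_\B$, which is nowhere dense by Proposition~\ref{prop:empty}.
\end{proof}

\section{Two contraction ratios}

This section is devoted to Theorem~\ref{thm:2}. With only two bases, the analogue of $\Gamma(\mathbf w)$ is infinite, so we construct the required path directly. Until the final proof, we assume that $\log p/\log q\notin\mathbb{Q}$. We write $P=p^N$ and $Q=q^N$.

A \emph{site} is a pair $z=(i,j)$ of non-negative integers. We measure distances in the norm $|(i,j)|=|i|+|j|$. For $y\in[0,1)$, let
\[
  E_0=E_0(y)=\left\{(i,j):\{P^iQ^jy\}<\frac1{\min(P,Q)}\right\}.
\]
Define scales by $\lambda_{k+1}=\lambda_k^{3/2}$ and $D_k=\lambda_k^{5/4}$. Here $\lambda_0$ is a large constant which depends on $p$ and $q$, but not on $N$. In particular, we require that
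\begin{equation}\label{eq:slopes}
  8\sum_{k=0}^\infty\lambda_k^{-1/4}\leq\frac12 .
\end{equation}
We remove isolated clusters from $E_0$, one scale at a time, by setting
\[
  E_{k+1}=\{z\in E_k:\ \lambda_k<|z-z'|\leq D_k\text{ for some }z'\in E_k\}.
\]
Finally, let $A_k(z)=\{y\in[0,1):z\in E_k(y)\}$.

\subsection{The forbidden sites are sparse}

\begin{lemma}\label{lem:cov}
There is $c=c(p,q)>0$ such that if $\lambda_0$ is large enough, then for all $N\geq1$, $k\geq0$ and all sites with $|z-z'|>\lambda_k$,
\[
  \Leb\big(A_k(z)\cap A_k(z')\big)\leq\Leb(A_k(z))\,\Leb(A_k(z'))+e^{-cN\lambda_k}.
\]
\end{lemma}

\begin{proof}
Whether $z\in E_k$ depends only on the part of $E_0$ within distance $R=\floor{\sum_{l<k}D_l}$ of $z$. For large $\lambda_0$ we have $R\leq2\lambda_k^{5/6}$.

Write $z=(i,j)$, and put
\[
  a=P^{\max(i-R,0)}Q^{\max(j-R,0)},\qquad H=(PQ)^{2R+1}.
\]
Then $\mathbf 1_{A_k(z)}(y)=f(ay)$ for a function $f\colon\T\to\{0,1\}$ which is constant on each interval $[l/H,(l+1)/H)$. This function has total variation at most $H$, so $|\widehat f(n)|\leq H/(2\pi|n|)$ for $n\neq0$.

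Define $a'$ and $f'$ in the same way for $z'$, and write $a/a'=u/v$ in lowest terms. By Parseval's identity, the covariance of $f(ay)$ and $f'(a'y)$ is at most
\begin{equation}\label{eq:cov}
  \sum_{n\neq0}|\widehat f(vn)|\,|\widehat{f'}(-un)|\leq\frac{H^2}{uv}.
\end{equation}

We have $a/a'=P^\alpha Q^\beta$ with $|\alpha|+|\beta|\geq|z-z'|-2R\geq\lambda_k/2$. Moreover,
\[
  \log(uv)=N\sum_{\ell\text{ prime}}\big|\alpha v_\ell(p)+\beta v_\ell(q)\big|\log\ell .
\]
Since $p$ and $q$ are multiplicatively independent, the last sum defines a norm of $(\alpha,\beta)\in\mathbb{R}^2$. Thus $uv\geq e^{2cN\lambda_k}$ for some $c=c(p,q)>0$. On the other hand, $H^2=(pq)^{(4R+2)N}\leq e^{cN\lambda_k}$ if $\lambda_0$ is large. The claim now follows from \eqref{eq:cov}.
\end{proof}

From now on $\lambda_0$ is fixed. We call $y\in[0,1)$ \emph{good} if, for every $k\geq0$, the set $E_k(y)$ contains no site with $|z|\leq D_k$.

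\begin{lemma}\label{lem:good}
The Lebesgue measure of the set of good points tends to $1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$ and $\rho_k=\sup_z\Leb(A_k(z))$. We have $\rho_0=1/\min(P,Q)$. So for all large $N$,
\[
  \rho_0\leq\varepsilon\lambda_0^{-10},\qquad
  e^{-cN\lambda_k}\leq\varepsilon\lambda_k^{-20}\quad\text{for every }k\geq0 .
\]
We claim that $\rho_k\leq\varepsilon\lambda_k^{-10}$ for every $k$. A ball of radius $D_k$ contains at most $9\lambda_k^{5/2}$ sites. If the claim holds for $k$, then Lemma~\ref{lem:cov} gives
\[
  \rho_{k+1}\leq9\lambda_k^{5/2}\big(\rho_k^2+e^{-cN\lambda_k}\big)
  \leq18\varepsilon\lambda_k^{-35/2}\leq\varepsilon\lambda_k^{-15}=\varepsilon\lambda_{k+1}^{-10}.
\]
This proves the claim. The points which are not good therefore have measure at most $\sum_k9\lambda_k^{5/2}\rho_k\leq\varepsilon$.
\end{proof}

\subsection{Construction of the expansion}

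\begin{lemma}\label{lem:avoid}
Every good point belongs to $\Lambda_N$.
\end{lemma}

\begin{proof}
Let $y$ be good. For a site $z=(i,j)$, put $\tau(z)=i+j$ and $h(z)=i-j$. Then
\[
  |z-z'|=\max\big(|\tau(z)-\tau(z')|,\,|h(z)-h(z')|\big).
\]
Fix an integer $T\geq1$, and choose $n$ with $D_n\geq T$. We construct functions $\psi_n,\dots,\psi_0\colon[0,T]\to\mathbb{R}$ such that $\psi_k(0)=0$, the Lipschitz constant of $\psi_k$ is at most $8\sum_{l\geq k}\lambda_l^{-1/4}$, and
\begin{equation}\label{eq:avoid}
  |h(z)-\psi_k(\tau(z))|\geq\lambda_k\qquad\text{for all }z\in E_k\text{ with }\tau(z)\leq T.
\end{equation}
By \eqref{eq:slopes}, all these Lipschitz constants are at most $1/2$, and $D_k\geq16\lambda_k$.

As $y$ is good, we may take $\psi_n=0$. Suppose that $\psi_{k+1}$ is given. Call $z\in E_k$ an \emph{obstacle} if $\tau(z)\leq T$ and $|h(z)-\psi_{k+1}(\tau(z))|<\lambda_k$. By \eqref{eq:avoid} for $k+1$, no obstacle belongs to $E_{k+1}$.

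If there are no obstacles, put $\psi_k=\psi_{k+1}$. Otherwise, let $\delta(t)$ be the minimum of $|t-\tau(z)|$ over all obstacles $z$, and put
\[
  \psi_k=\psi_{k+1}+\varphi,\qquad
  \varphi(t)=4\lambda_k\min\left(1,\max\left(0,2-\frac{2\delta(t)}{D_k}\right)\right).
\]
The Lipschitz constant of $\varphi$ is at most $8\lambda_k^{-1/4}$. Every obstacle has $\tau(z)>D_k$, because $y$ is good. Hence $\varphi(0)=0$.

Suppose that a site $z'\in E_k$ with $t'=\tau(z')\leq T$ violates \eqref{eq:avoid}. Then $\varphi(t')>0$. Indeed, if $\varphi(t')$ were zero, then $z'$ would be an obstacle, which would force $\varphi(t')=4\lambda_k$. So there is an obstacle $z$ with $|\tau(z)-t'|<D_k$. We also have $|h(z')-\psi_{k+1}(t')|<5\lambda_k$, and therefore
\[
  |h(z)-h(z')|\leq6\lambda_k+D_k/2\leq D_k .
\]
Thus $|z-z'|\leq D_k$. Since $z\in E_k\setminus E_{k+1}$, it follows that $|z-z'|\leq\lambda_k$. Consequently $\varphi(t')=4\lambda_k$ and $|h(z')-\psi_{k+1}(t')|<3\lambda_k$. This gives $|h(z')-\psi_k(t')|>\lambda_k$, a contradiction. The construction is complete.

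For $t=0,1,\dots,T$, let
\[
  i_t=\floor{\frac{t+\psi_0(t)}2},\qquad j_t=t-i_t .
\]
The sequence $(i_t,j_t)$ starts at the origin, and at each step exactly one coordinate increases by one. Moreover, $|i_t-j_t-\psi_0(t)|<2<\lambda_0$. By \eqref{eq:avoid}, none of these sites belongs to $E_0$.

Put $B_t=P^{i_t}Q^{j_t}$ and $x_t=\{B_ty\}$. For $t<T$ and $b=B_{t+1}/B_t\in\{P,Q\}$, we have $x_t=S_{b,d}(x_{t+1})$ with $d=\floor{bx_t}\geq1$. Hence $y=x_0$ lies in the image of $[0,1]$ under a composition of $T$ maps of $\mathcal{S}_{\{P,Q\}}$. Since $T$ was arbitrary, $y\in\Lambda_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The interior is empty by Proposition~\ref{prop:empty}. Part (2) follows from Lemmas~\ref{lem:good} and~\ref{lem:avoid}.

In part (1), both bases are powers of an integer $\beta\geq2$. For almost every $y$ there is $k\geq1$ with $0<\{\beta^ky\}<(b^*)^{-2}$. Given any sequence of bases, let $n$ be the first index with $B_n\geq\beta^k$. Then $B_n/\beta^k$ is an integer smaller than $b^*$, so $0<\{B_ny\}<1/b^*$. By \eqref{eq:path}, $y\notin\Lambda_N$.
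\end{proof}

\section{Dimension of typical level sets}

We now prove Theorem~\ref{thm:4}. We use the notation of Section~\ref{sec:ac} with $m=210$.

\subsection{Construction of the function}

For $b\in\B$ and $0\leq d\leq b-1$, join the points $d/b$ and $(d+1)/b$ by
\[
  n(b,d)=2\big(1-G(d/b)\big)+\mathbf 1_{b=210}
\]
edges. These edges and their endpoints form a multigraph. Since $G$ has integral zero, the number of edges is
\[
  M=210+2\sum_{b\in\B}b=4830,
\]
and their total length is $9$.

The $210$ edges coming from the term $\mathbf 1_{b=210}$ form a path from $0$ to $1$. All other edges come in pairs, so $0$ and $1$ are the only vertices of odd degree. By \eqref{eq:sym}, both have degree one.

For fixed $b$, the number $n(b,d)$ depends only on the interval $[k/210,(k+1)/210)$ containing $d/b$. Hence every edge is connected to the above path, and the multigraph is connected. By Euler's theorem, there is a walk
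\[
  0=y_0,\ y_1,\ \dots,\ y_M=1
\]
which uses every edge exactly once. Let $S_1,\dots,S_M$ and $F$ be defined from these points as in \eqref{eq:F}, and put $r_j=|y_j-y_{j-1}|$.

\begin{lemma}\label{lem:two}
The self-similar measures of $\{S_j\}_{j=1}^M$ with weights $p_j=1/M$ and with weights $p_j=r_j/9$ both have densities in $L^2$.
\end{lemma}

\begin{proof}
Let $\theta_{210}=2/3$, and let $\theta_b=1$ for the other three bases. For the two choices of $(p_j)$, the total weight of the maps with image $[d/b,(d+1)/b]$ is given by \eqref{eq:weights} with
\[
  \mathbf w=\tfrac1{23}(3,4,6,10)\quad\text{and}\quad\mathbf w=\tfrac19(3,2,2,2),
\]
respectively.

By \eqref{eq:sym} and uniqueness, $\mu_{\mathbf w,\theta}$ is invariant under $x\mapsto1-x$. Its image under $S_j$ therefore does not depend on the orientation of $S_j$. So $\mu_{\mathbf w,\theta}$ is the self-similar measure in question.

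In both cases $4\min_bw_b\geq12/23$. By Lemma~\ref{lem:green}, we can apply Proposition~\ref{prop:ac} with $r=2$ and $\eta\leq\frac{16}{210}\cdot\frac{23}{4}<1$.
\end{proof}

\subsection{Lebesgue typical and topologically typical levels}

\begin{lemma}\label{lem:levels}
For $\Leb$-almost every $y\in[0,1]$ we have $\dim_{\rm H}L_y=s_0-1$.
\end{lemma}

\begin{proof}
Let $N_n(y)$ be the number of words $\iiv$ of length $n$ with $y\in S_{\iiv}[0,1]$. By \eqref{eq:F}, the set $L_y$ is covered by $N_n(y)$ intervals of length $M^{-n}$. Since $\int N_n\,\mathrm{d}\Leb=9^n$, the Borel--Cantelli lemma shows that for almost every $y$ we have $N_n(y)\leq n^29^n$ for all large $n$. This gives the upper bound.

For the lower bound, let $\nu$ be the Bernoulli measure on $\{1,\dots,M\}^{\mathbb N}$ with weights $r_j/9$. Let $\sigma$ be the left shift, and put $\Pi(\omega)=\lim_nS_{\omega|_n}(0)$. By Lemma~\ref{lem:two}, the measure $\Pi_*\nu$ has a density $W\in L^2$. For a word $\iiv$ of length $n$, the projection of the restriction of $\nu$ to the cylinder $[\iiv]$ has density $9^{-n}W\circ S_{\iiv}^{-1}$ on $S_{\iiv}[0,1]$.

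We first check that $W>0$ almost everywhere, by a standard density argument (compare \cite{MS}). The set $\{W>0\}$ has positive measure, and up to null sets it contains its image under every $S_{\iiv}$. Every point of $[0,1]$ lies in arbitrarily short intervals $S_{\iiv}[0,1]$. Hence $[0,1]\setminus\{W>0\}$ has no density points, and it is a null set.

Let $\nu_y$ be the conditional measure of $\nu$ given $\Pi=y$. For almost every $y$ and $\nu_y$-almost every $\omega$,
\[
  \nu_y([\omega|_n])=\frac{9^{-n}\,W(\Pi(\sigma^n\omega))}{W(y)}\qquad\text{for every }n .
\]
By shift invariance and Markov's inequality,
\[
  \nu\{\omega:W(\Pi(\sigma^n\omega))>n^2\}\leq n^{-2}\|W\|_2^2 .
\]
So for almost every $y$ and $\nu_y$-almost every $\omega$, we have $\nu_y([\omega|_n])\leq n^29^{-n}/W(y)$ for all large $n$.

The point $x(\omega)=\sum_n(\omega_n-1)M^{-n}$ satisfies $F(x(\omega))=\Pi(\omega)$. Thus $x_*\nu_y$ is a non-atomic probability measure on $L_y$. Billingsley's lemma gives $\dim_{\rm H}L_y\geq\log9/\log M$.
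\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
Part (2) is Lemma~\ref{lem:levels}. Together with Marstrand's slicing inequality, it shows that the graph has Hausdorff dimension at least $s_0$. The graph is covered by $M^n$ rectangles of width $M^{-n}$ and total height $9^n$. Hence it is covered by $(9M)^n+M^n$ squares of side $M^{-n}$, and its upper box dimension is at most $s_0$. By \eqref{eq:F}, the occupation measure is the self-similar measure with weights $1/M$. So Lemma~\ref{lem:two} completes the proof of (1).

We turn to (3). The vertices $0$ and $1$ have degree one. Thus $0\in S_j[0,1]$ only for $j=1$, and $1\in S_j[0,1]$ only for $j=M$. Iterating \eqref{eq:F}, we get $L_0=\{0\}$ and $L_1=\{1\}$.

Let $y=k/210^n\in[0,1]$ and $x\in L_y$. By \eqref{eq:F}, there are $x'\in[0,1]$ and a word $\iiv$ of length $n$ such that
\[
  M^nx-x'\in\Z,\qquad y=S_{\iiv}(F(x')).
\]
The map $S_{\iiv}$ has the form $z\mapsto(e\pm z)/B$ with $e\in\Z$ and $210^n\mid B$. Therefore $F(x')$ is an integer, and so $x'\in\{0,1\}$. We conclude that $L_y\subset M^{-n}\Z$, which shows that $L_y$ is finite. These levels $y$ are dense in $[0,1]$.

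Finally, let $U_k$ be the set of those $y\in[0,1]$ for which $L_y$ can be covered by finitely many open intervals $I$ with $\sum_I|I|^{1/k}<1/k$. This set is open in $[0,1]$, because $F$ is continuous on a compact interval. It is dense by the previous paragraph. On the residual set $\bigcap_kU_k$ we have $\dim_{\rm H}L_y=0$.
\end{proof}

\end{document}
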